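\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{statement}[theorem]{Statement}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\Span}{Span}

\title{On Freiman's theorem with polynomial bounds\\ and almost logarithmic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center} Annotation. \end{center}

{\it\small
Suppose that a finite subset $A$ of an Abelian group satisfies $|A+A|\le K|A|$, $K\ge2$.
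We prove that $A$ is covered by $K^{O(1/\eps)}$ translates of a convex coset progression
of size at most $K^{O(1/\eps)}|A|$ and rank $O(\eps^{-1}\log^{1+\eps}K)$.
Thus the size and the number of translates are as the Polynomial Freiman--Ruzsa conjecture
predicts, and only the rank is larger. The best previous bound for these two quantities
involved the factor $K^{O(\log\log K)}$.
With rank $\log^{O(1/\eps)}K$ we find a convex coset progression $P$ such that
$|A\cap P|^2\gg_\eps K^{-1-\eps}|A||P|$. Here the exponent $1$ is best possible.
}

\section{Introduction.}

Throughout the paper $G$ is an Abelian group and $A\subseteq G$ is a finite nonempty set.
We write $kB$ for the $k$--fold sumset $B+\dots+B$. Logarithms are natural, and the constants
in $O(\cdot)$ and $\ll$ are absolute unless a subscript is shown.

A {\it convex progression of rank $r$} is a set $\varphi(\mathcal K\cap\Z^r)$, where
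$\mathcal K\subseteq\R^r$ is a convex body symmetric about the origin and
$\varphi:\Z^r\to G$ is a homomorphism. The sum of such a set and a finite subgroup $H$ is a
{\it convex coset progression} of rank $r$. If $\mathcal K$ is a box, we get a
{\it coset progression}
\begin{equation}\label{f:box}
 H+\{n_1x_1+\dots+n_rx_r~:~n_i\in\Z,\ |n_i|\le N_i\}.
\end{equation}

By the theorems of Freiman \cite{Freiman} for $G=\Z$ and of Green and Ruzsa \cite{GR} in general,
a set with $|A+A|\le K|A|$ is covered by a bounded number of translates of a progression of
bounded rank and of size comparable to $|A|$. The central quantitative problem is the following
(see \cite{Sanders_survey,Raghavan}).

\begin{conjecture}[Polynomial Freiman--Ruzsa]\label{c:PFR}
If $|A+A|\le K|A|$, then $A$ is covered by $(3K)^{O(1)}$ translates of a convex coset progression
of size at most $(3K)^{O(1)}|A|$ and rank $O(\log 3K)$.
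\end{conjecture}

Gowers, Green, Manners and Tao \cite{GGMT,GGMT2} proved this in groups of bounded exponent.
For $G=\Z$ it is open. Lovett and Regev \cite{LR} showed that convex bodies cannot be replaced by
boxes in the conjecture, and Manners \cite{Manners} showed that they can be replaced by ellipsoids.
Quasipolynomial bounds in arbitrary groups follow from a theorem of Sanders \cite{Sanders_BR}.

\begin{theorem}[Sanders]\label{t:Sanders}
If $|A+A|\le K|A|$, then $2A-2A$ contains a coset progression of rank $O(\log^{O(1)}3K)$
and size at least $\exp(-O(\log^{O(1)}3K))|A|$.
\end{theorem}

The strongest general result in the direction of Conjecture \ref{c:PFR} is due to
Raghavan \cite{Raghavan}.

\begin{theorem}[Raghavan]\label{t:Raghavan}
If $|A+A|\le K|A|$, then $A$ is covered by $e^{f}$ translates of a convex coset progression of
size at most $e^{f}|A|$ and rank at most $f$, where $f\ll\log 3K\cdot\log\log 3K$.
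\end{theorem}

These theorems say nothing when $K$ is a fixed power of $|A|$, since the progression may then be
a single point. An early result for such $K$ was obtained by Shkredov \cite{Shkredov}.
For $\Lambda=\{y_1,\dots,y_s\}$ put
$\Span\Lambda=\{\sum_i\eta_iy_i:\eta_i\in\{-1,0,1\}\}$.

\begin{theorem}[Shkredov]\label{t:Shkredov}
Let $\eps\in(0,1/4]$, let $|A|$ be large in terms of $\eps$, and let $|A+A|\le K|A|$ with
$K\le|A|^\eps$. Then $|A\cap\Span\Lambda|\ge\frac12K^{-1/2-\eps}|A|$ for some set $\Lambda$ with
$|\Lambda|\ll\eps^{-2}K\log|A|$.
\end{theorem}

Here the density is polynomial, but the structured set $\Span\Lambda$ can be exponentially larger
than $A$. Our main result makes both the size and the number of translates polynomial.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. Let $\eps\in(0,1]$ and
$|A+A|\le K|A|$. Then there is a convex coset progression $P$ of rank at most
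$C\eps^{-1}(\log 3K)^{1+\eps}$ such that
\[
 |P|\le(3K)^{C/\eps}|A|,\qquad |A\cap P|\ge(3K)^{-C/\eps}|A|,
\]
and $A$ is covered by at most $(3K)^{C/\eps}$ translates of $P$.
\end{theorem}

The constant does not depend on $\eps$, so Theorem \ref{t:Raghavan} is the special case where
$\eps$ is of order $1/\log\log K$. If the rank is allowed to be a larger power of $\log K$, we obtain
the correct power of $K$.

\begin{theorem}\label{t:sharp}
Let $\eps\in(0,1]$ and $|A+A|\le K|A|$. Then there is a convex coset progression $P$ of rank at most
$(2\log 3K)^{O(1/\eps)}$ such that
\begin{equation}\label{f:sharp}
 \frac{|A\cap P|}{|A|}\cdot\frac{|A\cap P|}{|P|}\gg_\eps K^{-1-\eps},
\end{equation}
and $A$ is covered by $O_\eps(K^{2+\eps})$ translates of $P$.
\end{theorem}

In particular $|A\cap P|\gg_\eps K^{-1-\eps}|A|$ and $|P|\ll_\eps K^{1+\eps}|A|$. So
Theorem \ref{t:sharp} is nontrivial for all $K\le|A|^{1-\eta}$, where $\eta>0$ is fixed.
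We know of no earlier theorem for $G=\Z$ in which the size and the number of translates are both
polynomial and the rank is polylogarithmic.

We do not prove Conjecture \ref{c:PFR}. Our rank is not $O(\log K)$, and the extra dimensions are
used in an essential way: one factor of our convex body is a polytope whose vertices depend on $A$.
We get nothing new for ellipsoids (see Note \ref{n:body}).

The plan of the paper is as follows. In \S\ref{s:connected} we introduce connected and saturated
pairs of random variables. The first notion is an entropic counterpart of the connected sets of
\cite{Shkredov}, and the second is dual to it. We find such pairs by minimizing a penalized Ruzsa
distance. This method comes from \cite{GGMT}, and Raghavan \cite{Raghavan} used it, with a penalty of
order $1/\log\log K$, to bound the entropy of long sums. We keep the penalty constant and minimize
twice, first over conditionings and then over sums. In \S\ref{s:progressions} we pass from entropy to
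progressions. Both theorems are proved in \S\ref{s:proof}. In the last section we show that the
exponent in (\ref{f:sharp}) cannot be improved, and that coset progressions do not attain it.

\section{On connected and saturated pairs.}\label{s:connected}

All random variables take finitely many values. We write $p_X$ for the distribution of $X$, $H$ for
entropy, $I$ for mutual information and $\KL$ for the Kullback--Leibler divergence. The terms of a sum
of $G$--valued variables are independent unless they have been defined jointly. Put
\[
 [T:W]=H(T+W)-H(W)=I(T;T+W)=\sum_tp_T(t)\,\KL(t+W\,\|\,T+W)
\]
and
\[
 \mathsf d(X,Y)=H(X+Y)-\tfrac12H(X)-\tfrac12H(Y)=\tfrac12\bigl([X:Y]+[Y:X]\bigr).
\]
These quantities are nonnegative. We use three standard facts:
\begin{gather}
 [T:W+W']\le[T:W], \label{f:KV}\\
 [T+T':W]=[T:W]+[T':W+T]\le[T:W]+[T':W], \label{f:chain}\\
 [T:W]\le\sum_tp_T(t)\,\KL(t+W\,\|\,Y)\quad\text{for every }Y. \label{f:centre}
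\end{gather}
The first is the data processing inequality, in the form of Kaimanovich and Vershik \cite{KV}.
The second follows from the definition and (\ref{f:KV}). The two sides of the third differ by
$\KL(T+W\,\|\,Y)$.

In this section $\lambda\in(0,1)$ and
\[
 \kappa=\frac{1+\lambda}2,\qquad L=\log 3K,\qquad M=\frac L\lambda .
\]
Note that $M\ge L\ge1$.

\begin{definition}
A pair $(X_1,X_2)$ is {\it connected} if
\[
 I(X_1+X_2;\xi_1,\xi_2)\le\kappa\bigl(I(X_1;\xi_1)+I(X_2;\xi_2)\bigr)
\]
whenever $(X_1,\xi_1)$ is independent of $(X_2,\xi_2)$.
\end{definition}

\begin{definition}
Let $\sigma>0$. A pair $(V_1,V_2)$ is {\it $\sigma$--saturated} if for all independent $T_1,T_2$
\[
 [T_1+T_2:V_1+V_2]\ge(1-\kappa)\bigl([T_1:V_1]+[T_2:V_2]\bigr)-\sigma .
\]
\end{definition}

We first show that a member of a connected pair consists of almost periods of a variable whose
entropy is not much larger.

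\begin{proposition}\label{p:outer}
Let $(X_1,X_2)$ be connected, let $\mathsf d(X_1,X_2)\le L$, and let $j\ge0$ be an integer. Then there
is $Z$ with $[X_1:Z]\le2\kappa^jL$ and $[Z:X_1]\le4(2\kappa)^jM$.
\end{proposition}

\begin{proof}
Let $Z_n$ be the sum of $n$ independent copies of $X_1+X_2$, and put $a_n=[X_1:Z_n]+[X_2:Z_n]$.
By (\ref{f:KV}), $a_1\le[X_1:X_2]+[X_2:X_1]\le2L$.

Apply connectedness to $\xi_1=X_1+Z_n$ and $\xi_2=X_2+Z_n'$, where $Z_n'$ is another copy of $Z_n$.
This gives
\[
 [X_1+X_2:Z_{2n}]=I(X_1+X_2;\xi_1+\xi_2)\le\kappa a_n .
\]
By (\ref{f:chain}) the left side equals $[X_1:Z_{2n}]+[X_2:Z_{2n}+X_1]$, which is at least $a_{2n+1}$
by (\ref{f:KV}). Thus $a_{2n+1}\le\kappa a_n$. Also $H(Z_{2n+1})-H(Z_n)\le(n+1)a_n$ by (\ref{f:chain}).

Put $n_i=2^{i+1}-1$ and $Z=Z_{n_j}$. Then $a_{n_i}\le2\kappa^iL$ and
\[
 H(Z)-H(Z_1)\le\sum_{i<j}2^{i+1}\cdot2\kappa^iL=4M\bigl((2\kappa)^j-1\bigr).
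\]
It remains to add the inequalities $H(Z_1)-H(X_1)\le2L$ and $H(X_1+Z)-H(Z)\le2L$.
\end{proof}

Dually, a member of a saturated pair has many almost periods. In the proof, adding independent copies
is replaced by conditioning on their differences. This is an entropic form of the sampling idea of
Croot and Sisask \cite{CS}.

\begin{proposition}\label{p:inner}
Let $j\ge0$ be an integer and $\sigma=(1-\kappa)\kappa^jL$. Let $(V_1,V_2)$ be $\sigma$--saturated with
$\mathsf d(V_1,V_2)\le L$. Then there is $T$ with $[T:V_1]\le9\kappa^jL$ and
$[V_1:T]\le18(2\kappa)^jM$.
\end{proposition}

\begin{proof}
For $p+q\ge1$, a {\it $(p,q)$--system} is an independent family of $p$ copies of $V_1$ and $q$ copies
of $-V_2$. Let $Y$ be one of its members, let $\omega$ be the list of all differences of its members,
and put $h(p,q)=H(Y\mid\omega)$. Given $\omega$, any member determines the others, so $h(p,q)$ does not
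depend on the choice of $Y$. Taking $V_1,V_2$ independent of the system, we have
\begin{align*}
 \Delta_1(p,q)&:=h(p,q)-h(p+1,q)=I(Y;V_1-Y\mid\omega)=H(V_1-Y\mid\omega)-H(V_1),\\
 \Delta_2(p,q)&:=h(p,q)-h(p,q+1)=I(Y;V_2+Y\mid\omega)=H(V_2+Y\mid\omega)-H(V_2).
\end{align*}
Enlarging the system refines $\omega$. Hence $\Delta_1,\Delta_2$ are nonnegative and nonincreasing in
each argument. Put $b_n=\Delta_1(n,n)+\Delta_2(n,n)$. Since $h(1,1)=H(V_1)+H(V_2)-H(V_1+V_2)$, we get
\[
 b_1\le\Delta_1(0,1)+\Delta_2(1,0)=2\,\mathsf d(V_1,V_2)\le2L .
\]

Take two independent $(n,n)$--systems, with data $(Y,\omega)$ and $(Y',\omega')$, and put
$\zeta=(V_1-Y,\,V_2+Y')$. By independence and the chain rule,
\[
 b_n=I(Y,Y';\zeta\mid\omega,\omega')
    =I(Y'-Y;\zeta\mid\omega,\omega')+I(Y;\zeta\mid\omega,\omega',Y'-Y).
\]
The variable $\zeta$ determines $Y'-Y+V_1+V_2$. Apply saturation to $T_1=-Y$ and $T_2=Y'$, conditioned
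on $(\omega,\omega')$, and average. We see that the first term on the right is at least
$(1-\kappa)b_n-\sigma$.

In the second term we condition on all the differences of a $(2n,2n)$--system, and $\zeta$ supplies the
differences involving two new members $V_1$ and $-V_2$. So this term equals
\[
 h(2n,2n)-h(2n+1,2n+1)=\Delta_1(2n,2n)+\Delta_2(2n+1,2n)\ge b_{2n+1}.
\]
Therefore $b_{2n+1}\le\kappa b_n+\sigma$. With $n_i=2^{i+1}-1$ we obtain
$b_{n_i}\le2\kappa^iL+\sigma/(1-\kappa)\le3\kappa^iL$ for $i\le j$.

Monotonicity also gives $h(n,n)-h(2n+1,2n+1)\le(n+1)b_n$. Moreover
$H(V_1)-h(1,1)=\Delta_2(1,0)\le2L$. Hence
\[
 H(V_1)-h(n_j,n_j)\le2L+6M\bigl((2\kappa)^j-1\bigr).
\]
In an $(n_j,n_j)$--system let $T_\omega$ be the variable $-Y$ conditioned on $\omega$. Then
$\E_\omega[T_\omega:V_1]=\Delta_1(n_j,n_j)\le3\kappa^jL$, and
\[
 \E_\omega[V_1:T_\omega]=\E_\omega[T_\omega:V_1]+H(V_1)-h(n_j,n_j)\le6(2\kappa)^jM .
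\]
By Markov's inequality, for some $\omega$ neither quantity exceeds three times the bound for its mean.
We take $T=T_\omega$.
\end{proof}

We now show that a set with small doubling gives pairs of both kinds. The two minimizations share one
budget, which is the reason for the exponent in Theorem \ref{t:sharp}.

\begin{theorem}\label{t:entropy}
Let $|A+A|\le K|A|$, let $j\ge0$ be an integer, and put
\[
 \delta=9\kappa^jL,\qquad E=18(2\kappa)^jM .
\]
Then there are independent variables $X,W,Z,T$ such that $X$ takes values in $A$ and, with $V=X+W$,

$1)$ $\log|A|+H(V)-2H(X)\le M$;

$2)$ $[X:Z]\le\delta$ and $[Z:X]\le E$;

$3)$ $[T:V]\le\delta$ and $[V:T]\le E$.
\end{theorem}

\begin{proof}
For variables $X_1,X_2$ with values in $A$ put
\begin{align*}
 \Phi&=\mathsf d(X_1,X_2)+\frac\lambda2\sum_{i=1}^2\bigl(\log|A|-H(X_i)\bigr)\\
     &=H(X_1+X_2)-\kappa\bigl(H(X_1)+H(X_2)\bigr)+\lambda\log|A| .
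\end{align*}
By compactness there is a pair minimizing $\Phi$; fix one. Comparison with the uniform distributions
gives $\Phi\le L$. Let $\xi_1,\xi_2$ be as in the definition of connectedness. Conditioned on any value
of $(\xi_1,\xi_2)$, the variables $X_1,X_2$ are still independent and take values in $A$. Averaging the
minimality of $\Phi$ over these values, we get
\[
 H(X_1+X_2\mid\xi_1,\xi_2)-\kappa\sum_iH(X_i\mid\xi_i)\ge H(X_1+X_2)-\kappa\sum_iH(X_i).
\]
This says that $(X_1,X_2)$ is connected.

For arbitrary $W_1,W_2$ put $V_i=X_i+W_i$ and
\[
 \Psi=\mathsf d(V_1,V_2)+\frac\lambda2\sum_{i=1}^2\bigl(H(V_i)-H(X_i)\bigr)\ge0 .
\]
Up to an additive constant, $\Psi$ equals $H(V_1+V_2)-(1-\kappa)(H(V_1)+H(V_2))$. For $W_1=W_2=0$ its
value is $\mathsf d(X_1,X_2)$. Choose $W_1,W_2$ so that $\Psi\le\mathsf d(X_1,X_2)$ and $\Psi$ is within
$\sigma=(1-\kappa)\kappa^jL$ of its infimum. Comparison with $(W_1+T_1,W_2+T_2)$ shows that $(V_1,V_2)$
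is $\sigma$--saturated.

We have $\mathsf d(V_1,V_2)\le\mathsf d(X_1,X_2)\le L$ and
\[
 \frac\lambda2\sum_{i=1}^2\bigl(\log|A|+H(V_i)-2H(X_i)\bigr)
 \le\Psi+\Phi-\mathsf d(X_1,X_2)\le L .
\]
After exchanging the indices if necessary, $1)$ holds for $X=X_1$ and $W=W_1$. Properties $2)$ and $3)$
follow from Propositions \ref{p:outer} and \ref{p:inner}.
\end{proof}

\section{On almost periods and convex progressions.}\label{s:progressions}

Keep the notation of Theorem \ref{t:entropy}, and note that $E\ge18M\ge18$. For $\rho\ge0$ put
\[
 B(\rho)=\Bigl\{t\in G~:~\sum_x|p_V(x+t)-p_V(x)|\le\rho\Bigr\}.
\]
These sets are symmetric and contain $0$. They are finite for $\rho<2$, and
$B(\rho)+B(\rho')\subseteq B(\rho+\rho')$. We also need the random variables
\[
 \alpha=\log\bigl(|A|\,p_X(X)\bigr),\qquad \beta=\log\frac{p_X(X)}{p_V(X+W)} .
\]
Thus $p_V(V)=e^{\alpha-\beta}/|A|$.

\begin{lemma}\label{l:balls}
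We have
\[
 \E(|\alpha|+|\beta|)\le M+4,\qquad |B(1/2)|\le e^{2E}|A|,\qquad |B(4\sqrt\delta)|\ge e^{-3E}|A| .
\]
\end{lemma}

\begin{proof}
By property $1)$, $\E(\alpha+\beta)\le M$. Clearly $\E e^{-\alpha}\le1$, and
$\E e^{-\beta}\le\sum_wp_W(w)\sum_xp_V(x+w)=1$. Since $|t|\le t+2e^{-t}$ for real $t$, the first
inequality follows.

Let $\Omega$ be the set where $p_V\ge e^{-4M-16}/|A|$. Then $|\Omega|\le e^{4M+16}|A|$, and
$\PP(V\in\Omega)\ge3/4$ by Markov's inequality. So $\PP(V+t\in\Omega)\ge1/2$ for $t\in B(1/2)$.
Summing over $t$, we get $|B(1/2)|\le2|\Omega|\le e^{2E}|A|$.

Let $T_0$ be the set of values $t$ of $T$ with $\KL(t+V\,\|\,T+V)\le2\delta$. By property $3)$,
$\PP(T\in T_0)\ge1/2$. By Pinsker's inequality, $T_0-T_0\subseteq B(4\sqrt\delta)$. Let $\chi$ be the
indicator of the event $T\in T_0$, and let $T^*$ be $T$ conditioned on this event. Then
\[
 \tfrac12[V:T^*]\le I(V;V+T\mid\chi)\le[V:T]+\log2\le E+1 .
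\]
Hence $\log|T_0|\ge H(T^*)\ge H(V)-2E-2$. Finally, $H(V)\ge H(X)\ge\log|A|-M$ by property $1)$.
\end{proof}

The next lemma adapts the passage from polynomial growth to convex progressions in Sanders' survey
\cite{Sanders_survey}. We include a proof because we need the progression to consist of almost periods.

\begin{lemma}\label{l:progression}
There is an absolute constant $C_1\ge1$ with the following property. Suppose that $F\ge1$, $\rho>0$,
$C_1F^3\rho\le1/2$ and $|B(1/2)|\le e^F|B(\rho)|$. Then there is a convex coset progression $Q$ of rank
at most $2F$ with $B(\rho)\subseteq Q\subseteq B(C_1F^3\rho)$.
\end{lemma}

\begin{proof}
Put $r=\lfloor2F\rfloor$, $\tau=1/(100r)$, $k=\lceil2F/\tau\rceil$ and $l=\lceil F\rceil+2$. Choose
$C_1$ so that $2lk\le C_1F^3$ for all $F\ge1$. Since $(1+\tau)^k>e^F$, there is $i\in\{1,\dots,k\}$ with
$|B((i+1)\rho)|\le(1+\tau)|B(i\rho)|$. Let $\mu$ be the uniform probability measure on $B(i\rho)$, and
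let $\Gamma$ be the set of characters $\gamma$ of $G$ with $|\widehat\mu(\gamma)|\ge1/2$. Taking
arguments in $(-\pi,\pi]$, define
\[
 \iota(x)=(\arg\gamma(x))_{\gamma\in\Gamma}\in\ell_\infty(\Gamma),\qquad
 Q_u=\{x\in G:\|\iota(x)\|_\infty\le u\}.
\]

For $t\in B(\rho)$ we have $\|\mu(\cdot+t)-\mu\|_1\le2\tau$. So $|1-\gamma(t)|\le4\tau$ for all
$\gamma\in\Gamma$, and $B(\rho)\subseteq Q_{7\tau}$.

Let $\nu$ be the $l$--fold convolution of $\mu$. It is supported in $B(li\rho)\subseteq B(1/2)$, so
$\|\nu\|_2^2\ge e^{-F}\|\mu\|_2^2$. Let $x\in Q_1$. Using Plancherel's theorem and treating $\Gamma$ and
its complement separately, we get
\[
 \|\nu(\cdot+x)-\nu\|_2^2\le\|\nu\|_2^2+4\cdot4^{1-l}\|\mu\|_2^2<2\|\nu\|_2^2 .
\]
Hence the supports of $\nu$ and $\nu(\cdot+x)$ meet. Therefore
$Q_1\subseteq B(2li\rho)\subseteq B(C_1F^3\rho)$, and $|Q_1|\le e^F|Q_{7\tau}|$.

Put $u=14\tau$ and $Q=Q_u$. Note that $(2r+3)u\le1$. The required inclusions hold, and it remains to
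show that $Q$ is a progression.

Consider sequences $x_1,\dots,x_s\in Q_{2u}$ for which the $2^s$ sets $Q_{u/2}+\sum_m\eta_mx_m$,
$\eta\in\{0,1\}^s$, are disjoint. If $s=r+1$, these sets lie in $Q_1$, and we get $2^{r+1}\le e^F$, which
is false. So a longest such sequence has $s\le r$. By its maximality, for every $x\in Q$ we have
\[
 x+x=\sum_m\eta_mx_m+x'\qquad\text{for some }\eta_m\in\{-1,0,1\},\ x'\in Q .
\]
The vector $2\iota(x)-\sum_m\eta_m\iota(x_m)-\iota(x')$ has coordinates in $2\pi\Z$ and norm at most
$(2r+3)u\le1$. So it is zero. Hence $\iota(x')$ is twice as far as $\iota(x)$ from the real linear span
of the $\iota(x_m)$. Since $Q$ is finite, $\iota(Q)$ lies in this span.

Let $\mathcal L$ be the group generated by $\iota(Q)$. For every $v\in\mathcal L$ there is $y\in G$ with
$\gamma(y)=\exp(\sqrt{-1}\,v_\gamma)$ for all $\gamma\in\Gamma$. If $\|v\|_\infty\le u$, then any such $y$
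lies in $Q$ and $\iota(y)=v$. Thus only finitely many $v\in\mathcal L$ have norm at most $u$, and
$\mathcal L$ is a lattice of rank at most $r$. Choosing such an element $y$ for each vector of a basis
of $\mathcal L$, we obtain a homomorphism $\varphi:\mathcal L\to G$. The set $Q_0$ is a finite subgroup,
and $x-\varphi(\iota(x))\in Q_0$ for $x\in Q$. Therefore
$Q=Q_0+\varphi(\{v\in\mathcal L:\|v\|_\infty\le u\})$.
\end{proof}

We finish the section with a simple observation, based on the familiar fact that the vertices of a cube
are in convex position.

\begin{lemma}\label{l:polytope}
Let $\Lambda=\{y_1,\dots,y_s\}\subseteq G$ and $x_0\in G$, and let $S$ be any nonempty subset of
$x_0+\Span\Lambda$. Then $S\cup(-S)\cup\{0\}$ is a convex progression of rank $2s+1$.
\end{lemma}

\begin{proof}
For $n\in\Z$ and $a,b\in\Z^s$ put $\varphi(n,a,b)=nx_0+\sum_i(a_i-b_i)y_i$. Choose
$\tilde S\subseteq\{1\}\times\{0,1\}^{2s}$ with $\varphi(\tilde S)=S$, and let $\mathcal K$ be the convex
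hull of $\tilde S\cup(-\tilde S)$.

An integer point of $\mathcal K$ with $n=1$ lies in the convex hull of $\tilde S$ and is a vertex of the
cube $\{1\}\times[0,1]^{2s}$. So it belongs to $\tilde S$. The case $n=-1$ is symmetric. A point of
$\mathcal K$ with $n=0$ has all its coordinates in $[-1/2,1/2]$. Hence
$\mathcal K\cap\Z^{2s+1}=\tilde S\cup(-\tilde S)\cup\{0\}$. A small closed neighbourhood of $\mathcal K$
is a symmetric convex body with the same integer points.
\end{proof}

\section{The proof of the main results.}\label{s:proof}

We keep the notation of \S\ref{s:progressions} and put $\theta=1/(8(M+5))$. Both theorems are deduced
from the following proposition.

\begin{proposition}\label{p:assembly}
Suppose that $\delta\le\theta/3$. Let $R\ge1$, and let $Q,B_0,D$ be finite nonempty sets such that

$(a)$ $Q$ is a convex coset progression of rank at most $R$;

$(b)$ $0\in B_0=-B_0$, $4B_0\subseteq Q$ and $|B_0|\ge e^{-R}|A|$;

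$(c)$ $D\subseteq B(\theta)$ and $|D+2Q|\le2|D|$.

\noindent Then there is a convex coset progression $P$ of rank $O(R+E)$ such that
\[
 |A\cap P|^2\gg M^{-4}e^{-M}|A||P| ,
\]
and $A$ is covered by $O(KM^4e^M(R+M))$ translates of $P$.
\end{proposition}

\begin{proof}
Put $N=e^{M+7}/(16\theta^4)$, so that $N\ll M^4e^M$. Let $A_0$ be the set of values $x$ of $X$ with
$\KL(x+Z\,\|\,X+Z)\le1/3$. By property $2)$ of Theorem \ref{t:entropy},
$\PP(X\notin A_0)\le3\delta\le\theta$. By (\ref{f:centre}),
\begin{equation}\label{f:A0}
 [Y:Z]\le1/3\quad\text{for every $Y$ with values in }A_0 .
\end{equation}

{\it Step 1. There is a nonempty set $A'\subseteq A_0$ with}
\begin{equation}\label{f:piece}
 |A|\,|A'+2Q|\le N|A'|^2 .
\end{equation}

Put $q(y)=\PP(V\in y-D)/|D|$. Since $D\subseteq B(\theta)$, we have $\|q-p_V\|_1\le\theta$. Hence
$\PP(q(V)<p_V(V)/2)\le2\theta$. By Lemma \ref{l:balls} and Markov's inequality, the event
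$|\alpha|+|\beta|\le M+5$ has probability at least $8\theta$. So with probability at least $4\theta$
\begin{equation}\label{f:good}
 X\in A_0,\qquad q(V)\ge p_V(V)/2,\qquad |\alpha|+|\beta|\le M+5 .
\end{equation}
The interval $[-M-5,M+5]$ is covered by at most $1/(2\theta)$ intervals of length one. So for some $u$
the event that (\ref{f:good}) holds and $u-1\le\alpha\le u$ has probability at least $8\theta^2$. Fix a
value $w$ of $W$ for which its conditional probability is at least $8\theta^2$. Let $A'$ be the set of
values of $X$ for which the event occurs when $W=w$.

Since $X$ and $W$ are independent, $\PP(X\in A')\ge8\theta^2$. On $A'$ we have $p_X\le e^u/|A|$, so
\[
 |A'|\ge8\theta^2e^{-u}|A| .
\]
On our event $\alpha-\beta\ge2\alpha-M-5\ge2u-M-7$. Thus for $x\in A'$ we have $q(x+w)\ge\tau$, where
$\tau=e^{2u-M-7}/(2|A|)$. Consequently, for every $y\in A'+2Q$,
\[
 \PP\bigl(V\in y+w-(D+2Q)\bigr)\ge\tau|D| .
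\]
The sum of the left side over all $y\in G$ is $|D+2Q|\le2|D|$. Hence
$|A'+2Q|\le2/\tau=4e^{M+7-2u}|A|$. Together with the bound for $|A'|$ this gives (\ref{f:piece}).
In particular,
\begin{equation}\label{f:piece2}
 |A'|\ge|A|/N,\qquad |A'+B_0|\le|A'+2Q|\le N|A'| .
\end{equation}

{\it Step 2. Fix $x_0\in A'$. There is a set $\Lambda$ with $|\Lambda|\ll R+E$ and}
\begin{equation}\label{f:span}
 A'\subseteq x_0+\Span\Lambda+2B_0 .
\end{equation}

We use an entropic version of Chang's covering argument \cite{Chang}. Suppose that
$y_1,\dots,y_s\in A'-x_0$ and that the $2^s$ sets $B_0+\sum_i\eta_iy_i$, $\eta\in\{0,1\}^s$, are disjoint.
Let $U$ be uniform on $B_0$, and let $Y_i$ be uniform on $\{0,y_i\}$. By (\ref{f:A0}) we have
$[Y_i:Z]=[x_0+Y_i:Z]\le1/3$. So (\ref{f:KV}) and (\ref{f:chain}) give
\[
 \log|B_0|+s\log2=H\Bigl(U+\sum_iY_i\Bigr)\le H\Bigl(U+Z+\sum_iY_i\Bigr)\le H(U+Z)+\frac s3 .
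\]
Let $X'$ be uniform on $A'$. Using (\ref{f:KV}), (\ref{f:A0}) and (\ref{f:piece2}), we get
\[
 H(U+Z)\le H(U+X'+Z)\le H(Z)+[X':Z]+[U:X']\le H(Z)+\tfrac13+\log N .
\]
Also $H(Z)\le H(X+Z)\le\log|A|+E$ by property $2)$. Since $\log2>2/3$, it follows that
$s\le3(R+E+\log N+1)\ll R+E$.

Take a longest sequence of this kind and put $\Lambda=\{y_1,\dots,y_s\}$. No element $x-x_0$ with
$x\in A'$ can be appended to it, and this is (\ref{f:span}).

{\it Step 3. The progression.} Put
\[
 S=(x_0+\Span\Lambda)\cap(A'+2B_0),\qquad P=\bigl(S\cup(-S)\cup\{0\}\bigr)+Q .
\]
By (\ref{f:span}) we have $A'\subseteq S+2B_0$. Hence
\begin{equation}\label{f:sandwich}
 A'+2B_0\subseteq S+4B_0\subseteq S+Q\subseteq A'+2Q .
\end{equation}
A sum of two convex progressions is a convex progression, defined by the product of the two bodies.
So by Lemma \ref{l:polytope} the set $P$ is a convex coset progression of rank at most $R+2s+1$.
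By (\ref{f:sandwich}), $A'\subseteq P$ and $|P|\le3|A'+2Q|$. Now (\ref{f:piece}) gives
$|A||P|\le3N|A\cap P|^2$.

{\it Step 4. The covering.} By Ruzsa's triangle inequality and (\ref{f:piece2}),
\[
 |A+B_0|\le\frac{|A+A'|\,|A'-B_0|}{|A'|}\le KN|A| .
\]
Let $A_1\subseteq A$ be a maximal set for which the translates $a+B_0$, $a\in A_1$, are disjoint. Then
$|A_1|\le KNe^R$ and $A\subseteq A_1+2B_0$.

Let $t$ be uniform on $A+A$. A given $a\in A_1$ lies in $t-A'$ with probability
$|A'|/|A+A|\ge1/(KN)$. By the union bound, $\lceil KN\log(2|A_1|)\rceil$ independent translates $t-A'$
cover $A_1$ with positive probability. The corresponding sets $t-A'+2B_0$ then cover $A$. Each of them
lies in $t+P$, by (\ref{f:sandwich}) and the symmetry of $P$. Their number is $O(KN(R+M))$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t:main}]
Let $\lambda\le1/30$, and let $c>0$ be a small absolute constant. Take the least $j$ for which
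$\delta E^{10}\le c$. Since $\kappa(2\kappa)^{10}=(1+\lambda)^{11}/2\le3/4$, we have
$\delta E^{10}\ll M^{11}(3/4)^j$. Hence $j\le C_2\log2M$ with an absolute constant $C_2\ge30$.
Now choose $\lambda=\eps/C_2$. Then
\[
 E=18M(1+\lambda)^j\le18M(2M)^{\eps}\ll\eps^{-1}L^{1+\eps}.
\]

Put $F=5E$, $\rho=16\sqrt\delta$, $\rho'=C_1F^3\rho$ and $k=\lceil2F\rceil$. Then
$(2k+2)\rho'\ll\sqrt c/E$, while $\theta\gg1/E$. So if $c$ is small enough, then $(2k+2)\rho'\le\theta$
and $\delta\le\theta/3$.

By Lemma \ref{l:balls}, $|B(1/2)|\le e^F|B(\rho/4)|$. Lemma \ref{l:progression} gives a convex coset
progression $Q$ of rank at most $10E$ with $B(\rho)\subseteq Q\subseteq B(\rho')$. Since $2^k>e^F$, there
is $i\in\{1,\dots,k\}$ with $|B((2i+2)\rho')|\le2|B(2i\rho')|$. So Proposition \ref{p:assembly} applies
with
\[
 B_0=B(\rho/4),\qquad D=B(2i\rho'),\qquad R=10E .
\]
The resulting progression $P$ has rank $O(E)$. The number of translates and the ratio
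$|A||P|/|A\cap P|^2$ are both at most $e^{O(M)}=(3K)^{O(1/\eps)}$. This ratio is an upper bound for
both $|P|/|A|$ and $|A|/|A\cap P|$, and the theorem follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t:sharp}]
Take $\lambda=(1+\eps/2)^{-1}$. Then $e^M=(3K)^{1+\eps/2}$ and $\kappa\le1-\eps/6$. Take the least $j$ for
which $16\sqrt\delta\le\theta$. Then $\delta\le\theta/3$, $j\ll\eps^{-1}\log2L$ and
$E\le(2L)^{O(1/\eps)}$.

Now $\delta$ is not small enough for Lemma \ref{l:progression}, and we use Theorem \ref{t:Sanders}
instead. By Lemma \ref{l:balls} the symmetric set $B'=B(4\sqrt\delta)$ satisfies $|B'|\ge e^{-3E}|A|$ and
$|2B'|\le e^{5E}|B'|$. So $4B'\subseteq B(\theta)$ contains a coset progression $Q^{(1)}$ of the form
(\ref{f:box}), with rank $r\le E^{O(1)}$ and size at least $\exp(-E^{O(1)})|A|$.

For $0<t\le1$ define $Q^{(t)}$ by replacing every $N_i$ with $tN_i$. Then
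$Q^{(t)}+Q^{(t')}\subseteq Q^{(t+t')}$ for $t+t'\le1$, and $Q^{(1)}$ is covered by at most $(4/t)^r$
translates of $Q^{(t)}$. Put $k=50(r+1)^2$ and $t=1/(2k)$. Since $2^{k-1}>(4/t)^r$, there is
$i\in\{1,\dots,k-1\}$ with $|Q^{((2i+2)t)}|\le2|Q^{(2it)}|$. Apply Proposition \ref{p:assembly} with
\[
 Q=Q^{(t)},\qquad B_0=Q^{(t/4)},\qquad D=Q^{(2it)},\qquad R=E^{O(1)} .
\]
The rank of $P$ is at most $(2L)^{O(1/\eps)}$. Since $M^4(R+M)\ll_\eps K^{\eps/2}$, we obtain
(\ref{f:sharp}) and the stated covering.
\end{proof}

The main theorem of \cite{Shkredov} assumes only that $A$ has many additive quadruples. Our result
extends to this setting.

\begin{corollary}
Let $\eps\in(0,1]$ and $K\ge1$. Suppose that the equation $a_1+a_2=a_3+a_4$ has at least $|A|^3/K$
solutions in $A$. Then there is a convex coset progression $P$ of rank
$O(\eps^{-1}(\log3K)^{1+\eps})$ with $|A\cap P|\ge(3K)^{-O(1/\eps)}\max(|A|,|P|)$.
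\end{corollary}

\begin{proof}
By the Balog--Szemer\'edi--Gowers theorem (see \cite{TV}) there is $A_*\subseteq A$ with
$|A_*|\ge(3K)^{-O(1)}|A|$ and $|A_*+A_*|\le(3K)^{O(1)}|A_*|$. Apply Theorem \ref{t:main} to $A_*$.
\end{proof}

\section{Sharpness and other classes of progressions.}

We first check that the exponent $1$ in (\ref{f:sharp}) cannot be lowered, even if rank $K^{o(1)}$ is
allowed.

\begin{statement}
Let $A$ be the standard basis of $\Z^n$ and $K=(n+1)/2$. Then $|A+A|=K|A|$, and every convex coset
progression $P$ of rank $r$ satisfies $|A\cap P|^2\le rK^{-1}|A||P|$.
\end{statement}

\begin{proof}
The set $P$ lies in a subspace of dimension at most $r$. So $|A\cap P|\le r\le r|A|/K$. Also
$|A\cap P|\le|P|$.
\end{proof}

Next, Theorem \ref{t:sharp} is false for coset progressions, whatever their rank.

\begin{statement}
Let $A=\{0,e_1,e_2,e_3\}^n\subseteq(\Z/2\Z)^{3n}$, where $e_1,e_2,e_3$ is a basis of $(\Z/2\Z)^3$, and let
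$K=(7/4)^n$. Then $|A+A|=K|A|$, and every translate $P$ of a coset progression satisfies
$|A\cap P|^2\le K^{-1.02}|A||P|$.
\end{statement}

\begin{proof}
Clearly $|A|=4^n$ and $|A+A|=7^n$. In this group $P$ is an affine subspace. We claim that
$|A\cap P|^2\le(9/4)^n|P|$. For $n=1$, an affine subspace of dimension $m$ contains at most $m+1$ points
of $A$, and $(m+1)^22^{-m}\le9/4$. For general $n$, project $P$ to the first factor $(\Z/2\Z)^3$. The
image and the nonempty fibres are affine subspaces, and these fibres have equal size. So the claim
follows by induction. Finally, $9/16<(7/4)^{-1.02}$.
\end{proof}

\begin{note}\label{n:body}
The body of our progression $P$ is a product of two bodies. The first defines $Q$, a set of almost
periods of size at least $e^{-R}|A|$. The second is the polytope of Lemma \ref{l:polytope}, which selects
translates of $Q$ and may have $\exp(O(R+E))$ vertices. A general convex progression of rank $r$ is only
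guaranteed to have doubling $e^{O(r)}$, and replacing its body by an ellipsoid as in \cite{Manners}
costs a factor $e^{O(r)}$. So Theorem \ref{t:main} does not describe the sets of small doubling by a
condition that in turn implies polynomially small doubling. For that one needs rank $O(\log K)$, that is,
Conjecture \ref{c:PFR} itself.
\end{note}

\end{document}
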